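\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Global solutions of a singular system]{Classification of global solutions of a singular system with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, for all $n$ and $m$, the global minimizers $u:\R^n\to\R^m$ with quadratic growth of
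$$\int\left(|\D u|^2+2|u|\right)dx.$$
Besides the solutions of the classical obstacle problem and the functions of one variable, there are exactly two kinds. The first are vortices, which we parametrize by their asymptotics. The second are planar solutions with a logarithmically thin zero set. Up to similarity there is one of these for each angle in $(0,120^\circ]$, and none for a larger angle. This gives the list of all shapes that almost minimizers can take at small scales around free boundary points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Singular cooperative system}
For $a\in\R^m$ put $\hat a=a/|a|$, with $\hat0=0$. The local minimizers of
\begin{equation}\label{energy}
\int\left(|\D u|^2+2|u|\right)dx
\end{equation}
among maps from a domain of $\R^n$ to $\R^m$ are the solutions of
\begin{equation}\label{sys}
\Delta u=\hat u .
\end{equation}
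This vectorial obstacle problem was introduced by Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW}. They proved that the free boundary is $C^{1,\beta}$ near the regular points, where the blowup is a half-space solution $\frac12((x\cdot\nu)^+)^2e$. De Silva, Jeon and Shahgholian \cite{DJS} extended this to almost minimizers. Higher regularity of the regular set was studied in \cite{FK}. Recently Du, Tang and Wang \cite{DTW} proved that solutions are $C^{1,1}$.

\subsection{Global solutions}
Near a point which is not regular, the shape of $u$ is described by the limits of $r_j^{-2}u(x_j+r_jx)$ with moving centers $x_j$. These limits need not be homogeneous.

\begin{definition}
A global solution is a solution of \eqref{sys} in $\R^n$ with $|u(x)|\le C(1+|x|^2)$. Its blowdowns are the limits of $r^{-2}u(rx)$ along sequences $r\to\infty$. A similarity is a transformation $u\mapsto r^{-2}Ru(x_0+rOx)$ with $r>0$, $O\in O(n)$, $R\in O(m)$.
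\end{definition}

For the classical obstacle problem ($m=1$, $u\ge0$), global solutions were classified by Sakai \cite{Sak} in the plane and, following \cite{ESW}, by Eberle, Figalli and Weiss \cite{EFW} in all dimensions. A nonzero global solution is a quadratic polynomial, or else its zero set is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of the last two. For $m=1$ and $u$ of both signs, one-dimensional symmetry goes back to Shahgholian, Uraltseva and Weiss \cite{SUW}. Their proof uses the Alt--Caffarelli--Friedman formula, which has no known counterpart for \eqref{sys}. Planar global solutions of a different, segregated system are classified in \cite{DSS}. For \eqref{sys} with $m\ge2$, it is shown in \cite{ASUW} that half-space solutions have least energy and are isolated among homogeneous solutions. We know of no earlier classification of global solutions, even for $n=m=2$.

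\subsection{Main results}
We identify the target $\R^2$ with $\C$, and regard $\R^k$ as a subspace of $\R^m$ when $k\le m$. Two families of homogeneous solutions will appear:
\begin{align*}
p_\theta(x_1,x_2)&=\tfrac12(x_2^+)^2e^{i\theta/2}+\tfrac12(x_2^-)^2e^{-i\theta/2},&&0<\theta\le\pi,\\
q_k(x)&=\frac{|x|\,x}{k+1},\quad x\in\R^k,&&k\ge2 .
\end{align*}

\begin{theorem}[Classification]\label{main}
Up to a similarity, every global solution $u:\R^n\to\R^m$ is one of the following:
\begin{enumerate}[\rm(i)]
\item $u=|u|e$, with $e$ a fixed unit vector and $|u|$ a global solution of the classical obstacle problem;
\item a function of one variable, as listed in Appendix~\ref{app};
\item a wedge $W_\theta(x_1,x_2)$ of Theorem~\ref{wedge}, with $0<\theta\le2\pi/3$;
\item a vortex $V_\phi(x_1,\dots,x_k)$ of Theorem~\ref{vortex}, with $2\le k\le\min(n,m)$.
\end{enumerate}
In particular, a global solution which is not of type {\rm(i)} depends on at most $m$ variables.
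\end{theorem}

\begin{theorem}[Wedges]\label{wedge}
Let $0<\theta\le\pi$. A global solution $\R^2\to\C$ which has $p_\theta$ as a blowdown and is not one-dimensional exists if and only if $\theta\le2\pi/3$. It is unique up to similarity. With a constant $c_\theta>0$, put
$$D(t)=c_\theta\,t^{-1}\ \text{ if }\theta<2\pi/3,\qquad D(t)=c_\theta\,t^{-1/2}\ \text{ if }\theta=2\pi/3 .$$
A suitable representative $W_\theta$ satisfies $|W_\theta-p_\theta|\le Cr^2D(\log r)$ on $\p B_r$ for large $r$. Its zero set on $\p B_r$ lies between two arcs centered at $(-r,0)$, both of angle $(1+o(1))D(\log r)$.
\end{theorem}

Let $\mathcal J_k$ be the span of the homogeneous solutions with degree in $[1,2)$ of the linearization of \eqref{sys} at $q_k:\R^k\to\R^m$. They are computed in Lemma~\ref{list}, and $\dim\mathcal J_k=m+k(k+1)/2$.

\begin{theorem}[Vortices]\label{vortex}
There is a bijection $\phi\mapsto V_\phi$ from $\mathcal J_k$ onto the set of global solutions $\R^k\to\R^m$ that have $q_k$ as a blowdown, with $V_0=q_k$. If the highest homogeneous part $\psi$ of $\phi-\phi'$ has degree $\gamma$, then $V_\phi-V_{\phi'}=\psi+o(|x|^\gamma)$ at infinity.
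\end{theorem}

As in \cite{DJS}, $u$ is an almost minimizer with gauge $r^\alpha$, $0<\alpha<2$, if its energy \eqref{energy} in each ball of radius $r$ is at most $1+r^\alpha$ times that of any competitor. Its free boundary is $\Gamma(u)=\p\{|u|>0\}\cap\{\D u=0\}$.

\begin{corollary}\label{almost}
Given $\e,A>0$ there is $r_0=r_0(n,m,\alpha,A,\e)>0$ with the following property. If $u$ is an almost minimizer in $B_1$ with energy at most $A$, $x_0\in\Gamma(u)\cap B_{1/2}$ and $r<r_0$, then $r^{-2}u(x_0+rx)$ is within $\e$ in $C^1(B_1)$ of a solution similar to one of {\rm(i)--(iv)}.
\end{corollary}

In place of the Alt--Caffarelli--Friedman formula we use a maximum principle for the range of $u$ and a count of Jacobi fields. The angle $120^\circ$ is the angle between the two ends of a zero-energy orbit of $U''=\hat U$ which misses the origin. The sign of this energy decides whether two slightly overlapping half-space solutions straighten out at large scales.

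Several tools are borrowed. The three-ball lemma follows Simon \cite{Sim}, and the dimension count is in the spirit of \cite{CM}. The alternative between neutral and decaying modes is as in \cite{MZ}. Theorem~\ref{vortex} is modeled on constructions of minimal hypersurfaces \cite{CHS,Cha}. Uniqueness is proved by using symmetries to remove modes of a difference, as in \cite{ADS}. Logarithmic rates near one-dimensional cones also occur for multiple membranes \cite{SY}.

\subsection{Notation}
We write
$$w^t(x)=e^{-2t}w(e^tx),\qquad N(w,t)=\|w^t\|_{L^2(B_1)},$$
and call $t$ the time. A function $w$ has \emph{growth $\gamma$} if $N(w,t)\le Ce^{(\gamma-2)t}$ for $t\ge0$. For a solution $u$ we put
$$z=x\cdot\D u-2u,\qquad\eta(t)=N(z,t),$$
so that $\p_tu^t=z^t$. A \emph{cone} is a nonzero $2$-homogeneous solution. We denote by $\cC_\theta$ and $\cV_k$ the compact families of cones $\R^n\to\R^m$ obtained from $p_\theta$ and $q_k$ by adding variables and applying linear isometries. We may always increase $n$ and $m$, so we take $n,m\ge2$. Given a cone $p$, we write $w^\perp=w-(w\cdot\hat p)\hat p$. We denote by $\Pi$ the orthogonal projection of $L^2(\p B_1)$ onto affine functions. Finally, $a\simeq b$ means $cb\le a\le Cb$, and $a\sim b$ means $a/b\to1$.

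\section{$2$-Homogeneous blowdowns}

In this section we find all cones and show that the blowdowns of a global solution are all of one type.

We use the following facts from \cite[Sections 3 and 4]{ASUW}. The Dirichlet problem for \eqref{sys} has a unique solution. Solutions belong to $W^{2,q}_{\rm loc}$ for all $q<\infty$ and are smooth where they do not vanish. Locally bounded sequences of solutions subconverge in $C^1_{\rm loc}$ to solutions. Moreover
\begin{gather}
\sup_{B_r(x)}|u|\ge\frac{r^2}{2n}\qquad\text{if }u(x)\ne0,\label{nondeg}\\
\frac d{dt}M(u^t)=2\int_{\p B_1}|z^t|^2,\qquad M(v):=\int_{B_1}\left(|\D v|^2+2|v|\right)-2\int_{\p B_1}|v|^2.\label{weiss}
\end{gather}
Hence the blowdowns of a global solution $u\not\equiv0$ are cones, and they form a compact connected set.

A \emph{variation} is a difference $w=u-\tilde u$ of two solutions, or an \emph{infinitesimal variation}
$$w=(b+\Omega x)\cdot\D u+cz+Ru\qquad(\Omega,R\text{ skew-symmetric}),$$
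in which case we put $\tilde u=u$. The latter is a limit, in $W^{1,2}_{\rm loc}$ and locally uniformly, of multiples of differences. If $a,b\ne0$ form an angle $\omega$, then $(\hat a-\hat b)\cdot(a-b)=(|a|+|b|)(1-\cos\omega)$ and $|a-b|^2-(|a|-|b|)^2=2|a||b|(1-\cos\omega)$. From this and Fatou's lemma, every variation satisfies
\begin{equation}\label{var}
\frac12\Delta|w|^2\ge|\D w|^2+2\,\frac{|w|^2-(w\cdot\zeta)^2}{|u|+|\tilde u|},\qquad\zeta=\frac{u+\tilde u}{|u|+|\tilde u|},
\end{equation}
where the last term is read as $0$ if $u=\tilde u=0$. In particular $|w|^2$ is subharmonic and Caccioppoli's inequality holds for $w$.

\begin{proposition}\label{cones}
A cone is a half-space solution, or a nonnegative quadratic form times a fixed vector, or belongs to some $\cC_\theta$ or $\cV_k$.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Let $p$ be a cone, $\rho=|p|$, $S=\p B_1$ and $\cO=S\cap\{\rho>0\}$. For an infinitesimal variation $w$ which is homogeneous of degree $\gamma$, \eqref{var} gives
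\begin{equation}\label{sphere}
\int_S|\D_Sw|^2+\int_\cO\frac{|w^\perp|^2}\rho\le\gamma(\gamma+n-2)\int_S|w|^2 .
\end{equation}

\emph{Step 1.} Suppose $\int_S(x\cdot e)p=0$ for some $e\neq0$. Then $\p_ep$ has mean zero on $S$. By \eqref{sphere} and the equality case in Poincar\'e's inequality, $\p_ep=Bx$ is linear. Thus $\hat p=\Delta p$ is invariant in the direction $e$, while $p(x+se)=p(x)+sBx+\frac{s^2}2Be$. Let $s\to\pm\infty$. If $Be\ne0$, then $\hat p$ is a.e.\ constant and $\rho$ is a quadratic form. If $Be=0$, then $B=0$ and the induction hypothesis applies.

Let $P$ be the span of the components of $p|_S$. We may now assume that $P$ projects onto the linear functions. Then $\dim P\ge n\ge2$. In particular the scalar cones in $\R^n$ are already classified.

\emph{Step 2.} Let $\mathcal S=-\Delta_S+1/\rho$, with form domain the closure of $C_c^\infty(\cO)$. Let $Y$ be the span of its eigenfunctions with eigenvalue at most $2n$. By truncation, $P$ lies in the form domain, and $\mathcal S=2n$ on $P$. If $f\ne0$ and $\Pi f=0$, then $\langle\mathcal Sf,f\rangle>\int|\D_Sf|^2\ge2n\int f^2$. So $\Pi$ is injective on $Y$, and $\dim Y\le n+1$.

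If $2n$ is the lowest eigenvalue, it is simple on each component $\cO_j$ of $\cO$. Then $\hat p$ is constant on $\cO_j$, and $\rho\chi_{\cO_j}\in Y$. Suppose $Y=P$. Then this case occurs, and each $\rho\chi_{\cO_j}$ is a linear function of $p$, hence a nonnegative scalar cone. There are at least two of them and they have disjoint positivity sets, so they are opposite half-space solutions. Thus $p$ is one-dimensional, against our assumption. Therefore $\dim P=n$, and $\Pi$ maps $Y$ onto the affine functions.

\emph{Step 3.} Let $w=\Omega x\cdot\D p$ with $\Omega$ skew. Choose $f\in Y^m$ with $\Pi f=\Pi w$, and put
$$Q(v)=\int_S\left(|\D_Sv|^2-2n|v|^2\right)+\int_\cO|v^\perp|^2/\rho .$$
We have $Q(w)\le0$ by \eqref{sphere}. Since $\Delta w=w^\perp/\rho$ in $\{\rho>0\}$, $w$ is $Q$-orthogonal to $f$. Hence
$$\int_\cO\frac{|(w-f)^\perp|^2}\rho\le Q(w-f)\le Q(f)=\langle(\mathcal S-2n)f,f\rangle-\int_\cO\frac{(f\cdot\hat p)^2}\rho\le0 .$$
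Equality holds throughout. So $w-f$ is a spherical harmonic of degree $2$, $\mathcal Sf=2nf$, and $f=w^\perp$ in $\cO$. If $2n$ is the lowest eigenvalue, then $f=w^\perp=0$. Otherwise its eigenspace is $P$. In both cases $f=Bp$ for a matrix $B$. Taking the Laplacian, we get $\Omega x\cdot\D\hat p=B\hat p$ in distributions.

The components of $\hat p$ therefore span a rotation invariant subspace of $L^2(S)$ of dimension at most $n$. It is not orthogonal to the linear functions, because $\int_Sx_i\hat p=(n+1)\int_Sx_ip$. So it is the space of linear functions. After an isometry $\hat p=x/|x|$. Then $p-q_n$ is a harmonic quadratic polynomial parallel to $x$. It has the form $(b\cdot x)x$, and harmonicity gives $b=0$.
\end{proof}

\begin{lemma}\label{range}
Let $p$ be a blowdown of a global solution $u$, $\ell\in\R^m$ and $\tau>0$. If $\ell\cdot p\ge\tau|p|$, then $\ell\cdot u\ge\tau|u|$.
\end{lemma}

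\begin{proof}
The free boundary of each cone has measure zero. By compactness and \eqref{nondeg}, there are $c_0>0$ and $t_0$ such that
$$|B_1\cap\{0<|u^t|<c_0\}|\le|B_{1/2}|/8\qquad\text{for }t\ge t_0.$$
For $\sigma>0$ the function $f_\sigma=(\sigma|u|-\ell\cdot u)^+$ is subharmonic, since $\Delta|u|\ge1$ where $u\neq0$. Suppose $f_\sigma^t\le\e$ in $B_1$, with $t\geq t_0$, and let $\sigma'=\sigma-\e/c_0>0$. In $B_1$ the function $f^t_{\sigma'}$ is at most $\e$ and vanishes outside $\{0<|u^t|<c_0\}$. By the mean value inequality it is at most $\e/8$ in $B_{1/2}$. That is, $f_{\sigma'}^{t-\log2}\le\e/2$ in $B_1$.

There are $t_j\to\infty$ and $\e_j\to0$ with $f_\tau^{t_j}\le\e_j$ in $B_1$. Iterating down from $t_j$ gives $f_{\tau-2\e_j/c_0}\le4r^2\e_j$ in $B_r$, for each fixed $r\ge e^{t_0}$ and large $j$. Let $j\to\infty$.
\end{proof}

\begin{proposition}\label{tri}
If a global solution is not of type {\rm(i)}, then all its blowdowns lie in one family $\cC_\theta$ or $\cV_k$. If $p_\theta$ is a blowdown and $\theta<\pi$, then $u$ takes values in $\Sigma_\theta=\{a\in\C:|\arg a|\le\theta/2\}\cup\{0\}$.
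\end{proposition}

\begin{proof}
If a blowdown has the form $|p|e$, Lemma~\ref{range} with $\ell=e$, $\tau=1$ gives $u=|u|e$. If $p_\theta$ is a blowdown and $\theta<\pi$, it gives $\ell\cdot u\ge0$ whenever $\ell\cdot e^{\pm i\theta/2}>0$. So $u$ and all its blowdowns take values in $\Sigma_\theta$. Any other blowdown then lies in some $\cC_{\theta'}$ with $\theta'\le\theta$, and exchanging the roles gives $\theta'=\theta$. In the remaining case the blowdowns lie in the union of the disjoint compact sets $\cC_\pi,\cV_2,\cV_3,\dots$, and we use connectedness.
\end{proof}

\section{Jacobi fields}

Here we linearize at the cones and reduce the case of $\cC_\theta$ to the plane. Let $\cC$ be one of the families $\cC_\theta$, $\cV_k$. For $p\in\cC$ use coordinates $(x',x'')\in\R^k\times\R^{n-k}$ in which $Z:=\{p=0\}=\{x'=0\}$. For $\cC_\theta$ we have $k=1$; we then write $y=x'$, and $e_\pm$ for the value of $\hat p$ on $\{\pm y>0\}$. A \emph{Jacobi field} is a map $v\in W^{1,2}_{\rm loc}$ with $v/|x'|\in L^2_{\rm loc}$ and
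$$\mathcal Lv:=\Delta v-v^\perp/|p|=0\quad\text{off }Z.$$

\begin{lemma}\label{list}
A Jacobi field in $B_R$ is a sum of homogeneous ones, which are orthogonal on spheres. Their degrees lie in a discrete subset of $[1,\infty)$, and are integers for $\cC_\theta$. Fields of degree less than $2$ do not depend on $x''$. Those of degree $2$ are the sums $v_0(x')+\sum x_i''v_i(x')$, with Jacobi fields $v_0$ of degree $2$ and $v_i$ of degree $1$. The fields $v(x')$ of degree at most $2$ are spanned by the following.
\begin{enumerate}[\rm(a)]
\item For $\cC_\theta$: $y^\pm e_\pm$, and $(y^\pm)^2f$ with $f\perp e_\pm$.
\item For $q_k$: in degree $1$, $x'$ and $\p_iq_k$; in degree $2$, $Rq_k$ with $R$ skew; and two spaces, of dimensions $m-k$ and $k(k+1)/2-1$, with degrees $\gamma\in(1,2)$ given respectively by
$$\gamma(\gamma+k-2)=k+1,\qquad\gamma(\gamma+k-2)=\tfrac12\big(5k+3-\sqrt{k^2+22k+25}\big).$$
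\end{enumerate}
\end{lemma}

\begin{proof}
For (a), solve $v''=2v^\perp/y^2$ with $v(0)=0$. For (b) we need the eigenvalues up to $2k$ of $v\mapsto-\Delta_Sv+(k+1)v^\perp$ on $S^{k-1}$.

On maps into $(\R^k)^\perp$ they are $k+1$ and $2k$, for constant and linear maps. Divergence free tangent fields have mean zero. On them the lowest eigenvalue is therefore $2k$, and it is attained by the rotations only. The remaining maps are spanned by $Yx'$ and $\D_SY$, where $Y$ is a spherical harmonic of degree $l$ and eigenvalue $\Lambda=l(l+k-2)$. We have
\begin{align*}
-\Delta_S(Yx')&=(\Lambda+k-1)Yx'-2\D_SY,\\
-\Delta_S\D_SY&=(\Lambda-k+3)\D_SY-2\Lambda Yx' .
\end{align*}
So $l=0$ gives the eigenvalue $k-1$, and $l\ge1$ gives the roots of
$$(\Lambda+k-1-\mu)(\Lambda+4-\mu)-4\Lambda=0 .$$
For $l=1$ these are $k-1$ and $2k+2$. For $l=2$ the smaller root is the one in (b) and lies in $(k-1,2k)$, and the larger exceeds $2k$. For $l\ge3$ we have $\Lambda\ge3k+3$. At $\mu=2k$ both factors are then positive and the left side equals $\Lambda(\Lambda-3k-1)+2(k+1)(k-2)>0$, so both roots exceed $2k$.

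As the lowest eigenvalue is positive, for $k\ge2$ the $L^2$ norm of $v/|x'|$ is locally controlled by those of $\D v$ and $v^\perp/|x'|$. For $k=1$ the same holds by Hardy's inequality if $v=0$ on $Z$. The condition $v/|x'|\in L^2$ allows us to cut off near $Z$. Hence Jacobi fields satisfy Caccioppoli's inequality, and they can be expanded in the eigenfunctions of a positive operator with compact resolvent on $\p B_1\setminus Z$. Finite energy excludes the negative powers of $|x|$. By difference quotients, $x''$-derivatives of Jacobi fields are Jacobi fields. So a homogeneous field is a polynomial in $x''$, whose top coefficients are Jacobi fields $v(x')$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{lin}
Let $w_j$ be multiples of variations, bounded in $L^2(B_R)$, with $u_j,\tilde u_j\to p\in\cC$ uniformly. Then a subsequence converges to a Jacobi field, weakly in $W^{1,2}_{\rm loc}(B_R)$ and smoothly off $Z$.
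\end{lemma}

\begin{proof}
By approximation we may assume that the variations are differences. Off $Z$, the $w_j$ solve linear systems which converge smoothly to $\mathcal Lv=0$. By \eqref{var} and Fatou's lemma, the limit satisfies $v^\perp/|x'|\in L^2_{\rm loc}$. This suffices for $k\ge2$. For $k=1$ it shows that the trace of $v$ on $Z$ is parallel to both $e_+$ and $e_-$. So the trace vanishes unless $e_-=-e_+$.

In that case suppose the trace is not zero. By Fubini's theorem and Fatou's lemma we find a segment $\{x''={\rm const},\ |y|\le s_0\}$ and a subsequence such that the right side of \eqref{var} has bounded integral on the segment, $w_j\to v$ uniformly there, and $v=ae_+\ne0$ at $y=0$. Let $s$ be small and $j$ large. On $[-s,s]$ we have $|a|/2\le|w_j|\le2|a|$, and $\phi_j=w_j\cdot\zeta_j$ passes from near $-a$ to near $a$. On the set $I=\{|y|\le s,\ |\phi_j|\le|a|/4\}$, the integral bound gives $\int_I(|u_j|+|\tilde u_j|)^{-1}\le C$. Also $|\p_y\zeta_j|\le Cs/(|u_j|+|\tilde u_j|)$, by $C^1$ convergence. Thus
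$$|a|/2\le\int_I|\p_y\phi_j|\le C(s^{1/2}+s),$$
which is false for small $s$.
\end{proof}

We say that $u$ is \emph{$\e$-close to $p$ at time $t$} if $|u^t-p|\le\e$ in $B_1$. A variation is $\e$-close to $\cC$ if $u$ and $\tilde u$ are $\e$-close to the same $p\in\cC$.

\begin{lemma}\label{three}
Suppose $\gamma>0$ is not the degree of a Jacobi field. There is $\e>0$ such that, for variations $\e$-close to $\cC$ at time $t+1$,
$$N(w,t)\ge e^{\gamma-2}N(w,t-1)\quad\Longrightarrow\quad N(w,t+1)\ge e^{\gamma-2}N(w,t).$$
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lin} gives a Jacobi field $v$ in $B_e$ with $N(v,0)=1$ and $N(v,\pm1)\le e^{\pm(\gamma-2)}$. Writing $N(v,t)^2=\sum c_j^2e^{2(\gamma_j-2)t}$, we get $\sum c_j^2\cosh2(\gamma_j-\gamma)\le\sum c_j^2=1$. This is impossible.
\end{proof}

\begin{lemma}\label{limit}
Let $w_j\not\equiv0$ be variations in $\R^n$ with growth $\gamma$, where the constant may depend on $j$. Suppose they are $\e_j$-close to $\cC$ at all times $t\ge0$, with $\e_j\to0$. Then $w_j/N(w_j,0)$ subconverges in $\R^n$ to a nonzero sum of Jacobi fields of degree at most $\gamma$.
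\end{lemma}

\begin{proof}
Take $\gamma'>\max(\gamma,0)$ with no degree in $(\gamma,\gamma']$. For large $j$ we have $N(w_j,t+1)<e^{\gamma'-2}N(w_j,t)$ for all $t\ge0$. Indeed, the opposite inequality would propagate by Lemma~\ref{three} and contradict the growth. Now apply Lemmas~\ref{lin} and \ref{list}.
\end{proof}

There are no degrees below $1$. With Caccioppoli's inequality this gives, for $p\in\cC$:
\begin{equation}\label{cyl}
\text{if }u-p\text{ has growth }\gamma<2,\text{ then }u\text{ does not depend on }x''.
\end{equation}
Indeed, $\p_{x_i''}u$ has growth $\gamma-1$, and we apply Lemma~\ref{limit} to its rescalings.

\begin{proposition}\label{planar}
A global solution with blowdowns in $\cC_\theta$ depends on at most two variables and takes values in a two-dimensional subspace.
\end{proposition}

\begin{proof}
Let $u^{t_j}\to p$ with $t_j\to\infty$. The derivatives $\p_eu$ have growth $1$. If they spanned three dimensions, we could choose $\p_{e_j}u^{t_j}\not\equiv0$ orthogonal in $L^2(B_1)$ to both fields $y^\pm e_\pm$. This contradicts Lemma~\ref{limit}.

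Next regard $u$ as a map into $\R^{m+1}$. The maps $(\ell\cdot u)e_{m+1}$, $\ell\in\R^m$, are infinitesimal variations with growth $2$. The Jacobi fields of degree at most $2$ with values in $\R e_{m+1}$ are spanned by $(y^\pm)^2e_{m+1}$. By the same argument, the components of $u$ span at most two dimensions.
\end{proof}

\section{Vortices}

We first show that solutions with blowdowns in $\cV_k$ are cylindrical, and then parametrize them.

\begin{proposition}\label{decay}
If the blowdowns of $u$ lie in $\cV_k$, then $u-p=O(|x|^{2-\e})$ for some $p\in\cV_k$ and $\e>0$, and $u$ does not depend on $x''$.
\end{proposition}

\begin{proof}
The energy $M$ is constant on $\cV_k$. By \eqref{weiss}, $\mathcal E(t)=M(\cV_k)-M(u^t)$ decreases to $0$. Choose $p\in\cV_k$ minimizing $\sigma=\|\Pi(u^t-p)\|_{L^2(\p B_1)}$, and put $w=u^t-p$. Integration by parts gives
$$-\mathcal E=\int_{B_1}|\D w|^2-2\int_{\p B_1}|w|^2+2\int_{B_1}\left(|u^t|-\hat p\cdot u^t\right).$$
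Write $w=\Pi w+h+w_1$, where $h$ is a homogeneous harmonic quadratic polynomial and the trace of $w_1$ has no harmonics of degree at most $2$. The quadratic part of the right side splits accordingly. It vanishes on $h$ and is coercive on $w_1$. Also $|u^t|-\hat p\cdot u^t\ge|w^\perp|^2/(2|u^t|)$. Hence
\begin{equation}\label{coer}
\mathcal E+\|w_1\|^2_{W^{1,2}(B_1)}+\int_{B_1\cap\{u^t\neq0\}}\frac{|w^\perp|^2}{|u^t|}\le C\sigma^2 .
\end{equation}
It follows that $\|h^\perp\|_{L^2(B_1)}\le C\sigma$. So $h$ is within $C\sigma$ of a harmonic quadratic polynomial $h_0$ with $h_0^\perp=0$.

We claim that $\sigma\le C\eta$ for large $t$. If not, take $t\to\infty$ with $\eta/\sigma\to0$. Since $\Pi$ is injective on $\cV_k$, we have $w\to0$. After isometries $p$ is fixed. The maps $(w-h_0)/\sigma$ subconverge weakly in $W^{1,2}(B_1)$ to some $v$. On compact sets disjoint from $Z$, the map $p+h_0$ eventually solves \eqref{sys}. By this and \eqref{coer}, $v$ is a Jacobi field. It is $2$-homogeneous because $\eta/\sigma\to0$. By Lemma~\ref{list},
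$$v=\Omega x\cdot\D p+Rp+(b\cdot x'')x'$$
with $\Omega,R$ skew. The last term is annihilated by $\Pi$. By the choice of $p$, $\Pi v$ is orthogonal to $\Pi(\Omega x\cdot\D p+Rp)=\Pi v$. But $\|\Pi v\|=1$. This proves the claim.

Since $|z|^2$ is subharmonic, we get $\mathcal E\le C\eta^2\le-C\dot{\mathcal E}$. So $\mathcal E$ and $\int_t^\infty\eta$ decay exponentially, and $u-p$ has growth $2-\e$ for some $p\in\cV_k$. The pointwise bound follows by subharmonicity, and the last assertion from \eqref{cyl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vortex}]
Now $n=k$ and $p=q_k$, so $\mathcal L$ has smooth homogeneous coefficients in $\R^k\setminus\{0\}$. We use two standard consequences of separation of variables (compare \cite{CHS}). If $\gamma>0$ is not a degree, then $\mathcal L$ has a linear right inverse $G_\gamma$ with $\sup|x|^{-\gamma}|G_\gamma f|\le C\sup|x|^{2-\gamma}|f|$. A solution of $\mathcal Lv=0$ near infinity with polynomial growth is a finite sum of homogeneous Jacobi fields and a bounded term.

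Call $V$ \emph{admissible} if it solves \eqref{sys} near infinity and $V-p=O(|x|^{2-\e})$ for some $\e\in(0,\frac12)$. Then $V+w$ solves \eqref{sys} if and only if
$$\mathcal Lw=\mathcal N(w):=\widehat{V+w}-\hat V-w^\perp/|p| .$$
For $w=O(|x|^{2-\e})$, the map $\mathcal N$ has Lipschitz constant $O(|x|^{-2-\e})$, and $\mathcal N(0)=0$. We extend $\mathcal N(w)$ by zero inside a large ball.

\emph{Step 1.} Let $V$ and $V+w$ be admissible, with $w=O(|x|^\gamma)$, $1\le\gamma<2$. Choose $\gamma'\in[\gamma-\e,\gamma-\e/2]$ which is not a degree, and expand $w-G_{\gamma'}\mathcal N(w)$. We find that $w$ is a sum of fields with degree in $(\gamma',\gamma]$, plus $O(|x|^{\gamma'})$. Repeating this, either $w=O(|x|^{\gamma'})$ with $\gamma'<1$, or $w$ is a nonzero homogeneous element of $\mathcal J_k$ plus a term of lower power growth. In the first case, if $V$ and $V+w$ are global, then $w\equiv0$ by Lemma~\ref{limit}.

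\emph{Step 2.} Let $V$ be admissible and let $\psi\in\mathcal J_k$ have degree $\gamma$. Decrease $\e$ so that $\gamma\le2-\e$, and choose $\gamma'\in(\gamma-\e,\gamma)$ which is not a degree. For large $R$, the map $\omega\mapsto G_{\gamma'}\mathcal N(\psi+\omega)$ is a contraction of the set $\{|\omega|\le|x|^{\gamma'}\text{ for }|x|>R\}$. So there is an admissible map $V+\psi+O(|x|^{\gamma'})$.

\emph{Step 3.} Each admissible $V$ is within $O(\log|x|)$ of a global solution. To see this, extend $V$ smoothly to $\R^k$. Then $f=\Delta V-\hat V$ is bounded and has compact support. Fix a ball $B\supset\operatorname{supp}f$ centered at $0$, so large that $|\int_B\hat V|\le|B|/2$ and $\int|f|\le|B|/4$. Let $u=V+w$ solve \eqref{sys} in $B_R\supset B$ with $w=0$ on $\p B_R$. Then
$$\int_{B_R}|\D w|^2+\int_{B_R}(\hat u-\hat V)\cdot w=\int_Bf\cdot w .$$
The second integrand is nonnegative, and is at least $|w|-2|V|-\hat V\cdot w$. If $c$ is the mean of $w$ over $B$, Poincar\'e's inequality yields
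$$\|\D w\|_{L^2(B_R)}^2+\tfrac14|B||c|\le C\left(1+\|\D w\|_{L^2(B)}\right)$$
with $C$ independent of $R$. Letting $R\to\infty$, we obtain an entire solution $V+w$ with $\D w\in L^2(\R^k)$. The $L^2$ average of $w$ over $B_r$ is $O(\log r)$, and $|w|^2$ is subharmonic outside $B$. This gives the bound.

\emph{Step 4.} For each admissible global $V$ and homogeneous $\psi\in\mathcal J_k$, Steps 2 and 3 let us fix a global solution $T(V,\psi)=V+\psi+{}$lower order terms, with $T(V,0)=V$. Define $V_\phi$ by starting from $q_k$ and applying $T$ with the homogeneous parts of $\phi$ in decreasing order of degree. This gives the stated asymptotics, and hence injectivity. A global solution with blowdown $q_k$ is admissible by Proposition~\ref{decay}. Step 1 determines the parts of $\phi$ one after another, and finally shows that the solution equals $V_\phi$.
\end{proof}

\section{Asymptotics of planar solutions}

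From now on $n=m=2$ and $p=p_\theta$. We derive a system of ordinary differential equations for the position of the two halves of a solution close to $p$. The functions $\kappa,\lambda$, the first integrals $a_\pm,\Psi_\pm$ and the profile $U_\theta$ are defined in Appendix~\ref{app}. When $\theta=\pi$, the symbol $\kappa(\vt)$ below stands for $\kappa(\pi)=1/8$.

Put $g(t,\vp)=u^t(\cos\vp,\sin\vp)$, and denote $\p_\vp$ by a prime. We also write $p$ for $p(\cos\vp,\sin\vp)$. Then
\begin{equation}\label{polar}
g''+4g=\hat g+f,\qquad f=-g_{tt}-4g_t .
\end{equation}
For a solution $G(\vp)$ of $G''+4G=\hat G+f$ put
$$\rho=|G|,\qquad E=\tfrac12|G'|^2+2\rho^2-\rho,\qquad L=G\wedge G'.$$
Then $E'=f\cdot G'$ and $L'=G\wedge f$. Where $\rho>0$ we have $(\arg G)'=L/\rho^2$ and
\begin{equation}\label{rho}
\rho'^2=2\rho-4\rho^2+2E-\frac{L^2}{\rho^2},\qquad\rho''+4\rho=1+\frac{L^2}{\rho^3}+f\cdot\hat G .
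\end{equation}

\begin{lemma}\label{junction}
Consider sequences, with the index omitted, of numbers $\de\to0$ and $0<\eta\to0$, and of solutions $G$ as above on $[-\vp_*,\vp_*]$, where $\vp_*=(\pi-\de)/2$. Assume that $\|f\|_{L^2}=O(\eta)$, $\rho'(\pm\vp_*)=0$ and $G-p\to0$ in $C^1$. Let $\vt=\arg G(\vp_*)-\arg G(-\vp_*)\to\theta$. Along a subsequence one of the following holds.
\begin{enumerate}[\rm(I)]
\item $E(0),L(0)=o(\eta)$. There is an interval $J=[\vp_{-1},\vp_1]$, with $\vp_{\pm1}=\mp\de/2+O(\eta^{2/3})$, such that $\rho=O(\eta^{4/3})$ on $J$ and $\rho\ge c\operatorname{dist}(\cdot,J)^2$. In particular $\de\le O(\eta^{2/3})$.
\item $\de/\eta^{2/3}\to+\infty$, and
$$E(0)=(1+o(1))\kappa(\vt)\de^2+o(\de^3+\eta),\qquad L(0)=(\lambda(\theta)+o(1))\de^3 .$$
With $s=|\vp|+\de$ and $G_0=\de^2U_\theta(\vp/\de)$,
\begin{equation}\label{profile}
|G-G_0|+s|G'-G_0'|\le(o(1)+C\vp^2)s^2 .
\end{equation}
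If $\theta<\pi$, the orbit with data $(G(0),G'(0))$ at $0$ has
\begin{equation}\label{angle}
a_--a_+\sim\de,\qquad\Psi_+-\Psi_-=\vt+O(\de^2+\eta\de^{-1/2}).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\vp_0\to0$ be a minimum point of $\rho$. Put
$$b_0=\rho(\vp_0)^{1/2}+|G'(\vp_0)|,\qquad b=b_0+\eta^{2/3}.$$
Then $b\to0$ and $\eta=o(b)$. Fix a large $K$; the constants $c,C$ will not depend on it. Let $\vp_1$ be the first point to the right of $\vp_0$ where $\rho=K^2b^2$.

On $[\vp_0,\vp_1]$, the equation for $E$ gives $\sup|G'|^2\le CK^2b^2+C\eta\sup|G'|$, so $|G'|\le CKb$. At $\vp_1$ we therefore have $|E|\le Cb^2$ and $|L|\le2b^3$, and $\rho'\simeq Kb$ by \eqref{rho}. Beyond $\vp_1$ we have $\rho''\ge\frac12-|f|$ until $\rho=\frac18$. After that, $\rho\ge c$ by the convergence to $p$. So on $[\vp_1,\vp_*]$, with $\bar s=\vp-\vp_1+Kb$,
$$\rho\simeq\bar s^2,\qquad|L|\le C(b^3+\eta\bar s^{5/2}).$$
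Consequently
\begin{equation}\label{tails}
\int_{\vp_1}^{\vp_*}\frac{L^2}{\rho^3}\le\frac{Cb}K+o(b),\qquad\int_{\vp_1}^{\vp_*}\frac{|L|}{\rho^2}\le\frac CK+o(1).
\end{equation}
The function $(\frac12-2\rho)\sin(2\vp+\de)-\rho'\cos(2\vp+\de)$ vanishes at $\vp_*$. Its derivative is $-(\rho''+4\rho-1)\cos(2\vp+\de)$. We integrate from $\vp_1$ to $\vp_*$, and do the same on the left of $\vp_0$, where $\vp_{-1}$ is defined in the same way. This gives
\begin{equation}\label{match}
\vp_{\pm1}-\rho'(\vp_{\pm1})=\mp\de/2+O(b/K)+o(b).
\end{equation}

\emph{Step 2.} Suppose $b_0=O(\eta^{2/3})$. Then $E$ and $L$ are $o(\eta)$ at $\vp_0$, hence also at $0$. The rest of (I) follows from Step 1.

Otherwise we may assume $b_0\sim b$. Then $b^{-2}G(\vp_0+by)$ subconverges in $C^1_{\rm loc}$ to a solution of $U''=\hat U$. Its modulus is minimal at $0$, and $(U(0),U'(0))\ne0$. In \eqref{tails} and \eqref{match}, let first the index and then $K$ tend to infinity. We get
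$$\hat U(\pm\infty)=e^{\pm i\theta/2},\qquad\vp_0+b\,a_\pm(U)=\mp\de/2+o(b).$$
By Appendix~\ref{app}, $U$ is a rescaled translate of $U_\theta$. So $\de\simeq b$, and $\de^{-2}G(\de y)\to U_\theta$ in $C^1_{\rm loc}$. This gives \eqref{profile} on $[\vp_{-1},\vp_1]$. Outside this interval, we integrate \eqref{rho} and $(\arg G)'=L/\rho^2$ using \eqref{tails}. We obtain \eqref{profile} with an extra error $Cs^2/K$, and $K$ is arbitrary. We also obtain the formula for $L(0)$, and $E(0)=(\kappa(\theta)+o(1))\de^2$. This finishes the case $\theta=\pi$.

\emph{Step 3.} Let $\theta<\pi$. Fix a small $s_0$. By \eqref{profile}, for $0\le\vp\le s_0$ the pair $(G/s^2,G'/s)$ stays in a compact subset of the set $\mathcal D_+$ of Appendix~\ref{app}. Since $\Psi_+$ is a first integral of $U''=\hat U$,
$$\frac d{d\vp}\Psi_+(G,G')=\p_2\Psi_+\cdot(f-4G),$$
where $\p_2$ is the derivative in the velocity. By homogeneity, $|\p_2\Psi_+|\le C/s$. Moreover $\Psi_+=\arg G+LI$, with $I$ homogeneous of degree $-3$, and $\p_2L\cdot G=0$. So $|\p_2\Psi_+\cdot G|\le C|L|/s^2$. As $|L|\le C(\de^3+\eta s^{5/2})$, the oscillation of $\Psi_+$ on $[0,s_0]$ is $O(\de^2+\eta\de^{-1/2})$. At $s_0$ it equals $\arg G(\vp_*)+O(\de^3+\eta)$. The same applies to $\Psi_-$, and \eqref{angle} follows. Finally, by \eqref{kl}, $E(0)=\kappa(\Psi_+-\Psi_-)(a_--a_+)^2+O(\de^4)$.
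\end{proof}

Suppose that $u$ is close to $\cC_\theta$ at time $t+1$. Then $|g(t,\cdot)|$ has two nondegenerate maxima $\vp_\pm(t)$ near those of the cone. Put
$$\psi_\pm=\arg g(t,\vp_\pm),\qquad\de=\pi-\vp_++\vp_-,\qquad\vt=\psi_+-\psi_-,\qquad\vs=\theta-\vt,$$
with continuous determinations for which $\de$ and $\vs$ are small. Thus $\de$ measures the overlap of the two halves. By interior estimates, the time derivatives of these quantities are $O(\eta(t+1))$.

Lemma~\ref{three}, with $\gamma=\frac32$ and $\gamma=\frac52$, applies to $z$. On a time interval where $u$ is close to $\cC_\theta$, it divides the integers $i$ into three consecutive ranges, which may be empty. In the first, $\eta(i+1)<e^{-1/2}\eta(i)$. In the third, $\eta(i+1)\ge e^{1/2}\eta(i)$. In the second, which we call \emph{neutral}, neither holds.

\begin{proposition}\label{ode}
Suppose that $u$ is $\e$-close to $\cC_\theta$ on $[t-\Lambda,t+\Lambda]$, and that the integers in this interval are neutral. As $\e\to0$ and $\Lambda\to\infty$, we have at time $t$ that $\de\ne0$ and
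\begin{gather*}
\eta\simeq|\kappa(\vt)|\de^2+|\de|^3,\qquad\dot\vp_++\dot\vp_-=o(\eta),\qquad\dot\psi_++\dot\psi_-=o(\eta),\\
\frac d{dt}|\de|=\frac4\pi\kappa(\vt)\de^2+o(\eta),\qquad\dot\vt=\frac{16}{3\pi}\lambda(\theta)|\de|^3+o(\eta).
\end{gather*}
\end{proposition}

\begin{proof}
We argue along a sequence, with $t=0$ and $u\to p$. The maps $z/\eta(0)$ subconverge to a nonzero Jacobi field $v$ with $N(v,t)\le Ce^{|t|/2}$. So $v$ has degree $2$. By Lemma~\ref{list}, on the upper and lower half circles,
$$g_t=-\dot\vp_\pm p'+i\dot\psi_\pm p+o(\eta),\qquad g_{tt}=o(\eta),$$
locally uniformly off the axis. Also $\eta\simeq\sum_\pm(|\dot\vp_\pm|+|\dot\psi_\pm|)$, and these derivatives change by $o(\eta)$ in bounded time.

By Caccioppoli's inequality there is a time in $[-1,0]$ at which $\|f\|_{L^2}=O(\eta)$ in \eqref{polar}. It suffices to prove the formulas at this time, since $\de$ and $\vt$ change by $O(\eta)$. Let $E_0,L_0$ and $E_\pi,L_\pi$ be the values at the midpoints of the two arcs between $\vp_-$ and $\vp_+$. We integrate $E'$ and $L'$ between the midpoints, using $\int_0^\pi|p'|^2=\frac\pi8$ and $\int_0^\pi|p|^2=\frac{3\pi}{32}$. The result is
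$$E_0-E_\pi=\mp\tfrac\pi2\dot\vp_\pm+o(\eta),\qquad L_0-L_\pi=\pm\tfrac{3\pi}8\dot\psi_\pm+o(\eta).$$
Apply Lemma~\ref{junction} to the two arcs, whose parameters are $\de$ and $-\de$. They are not both of type (II). They are not both of type (I), for then $\eta=o(\eta)$. After the reflection $x_1\to-x_1$ if necessary, (II) holds at $0$ and (I) at $\pi$. Then $\eta\simeq|E_0|+|L_0|$, and the formulas follow.
\end{proof}

Call a global solution a \emph{wedge} if its blowdowns lie in $\cC_\theta$ and it is not one-dimensional. Put $k_1=\frac4\pi\kappa'(\frac{2\pi}3)$ and $k_2=\frac{16}{3\pi}\lambda(\frac{2\pi}3)$. Define $D(t)$ as in Theorem~\ref{wedge}, with
$$c_\theta=\frac{\pi}{4|\kappa(\theta)|}\quad\text{if }\theta<\frac{2\pi}3,\qquad c_{2\pi/3}=(4k_1k_2)^{-1/4}.$$

\begin{lemma}\label{asym}
Let $u$ be a wedge. Then $\theta\le2\pi/3$. After linear isometries the following hold as $t\to\infty$.
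\begin{enumerate}[\rm(a)]
\item $\de\sim D$, $-\dot\de\simeq\eta\simeq D/t$, $\vp_++\vp_-=o(D)$ and $|u^t-p|\le CD$ in $B_1$. If $\theta=2\pi/3$, then $\vs\sim\sqrt{k_2/k_1}\,D$.
\item The zero set of $u$ is as described in Theorem~\ref{wedge}.
\item $|\p_t^jg|\le C_j\eta$ for $|\vp|\le2$ and $j\ge1$. Alternative {\rm(II)} holds on $[\vp_-,\vp_+]$ along every sequence $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $z\not\equiv0$ has growth $2$, large integers are not in the third range. If they were all in the first, then $u$ would differ from a cone by a map of growth $\frac32$, and would be one-dimensional by \eqref{cyl}. So they are neutral, and Proposition~\ref{ode} applies. After a reflection $\de>0$. Since $\de\to0$, we must have $\kappa(\theta)\le0$, that is, $\theta\le2\pi/3$. If $\theta<2\pi/3$, integration gives $\de\sim D$.

Let $\theta=2\pi/3$. By Proposition~\ref{tri}, $\vs\ge0$. Put $Y_\pm=\sqrt{k_2}\,\de\pm\sqrt{k_1}\,\vs$, and use the time $\bar t=\int\de^2dt$. Then
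$$\frac{dY_\pm}{d\bar t}=\mp\sqrt{k_1k_2}\,Y_\pm+o(Y_+).$$
Since $Y_+\to0$, we have $\bar t\to\infty$. The bounded quotient $Y=Y_-/Y_+$ satisfies $dY/d\bar t=2\sqrt{k_1k_2}\,Y+o(1)$, so $Y\to0$. Hence $\dot\de\sim-\sqrt{k_1k_2}\,\de^3$, and again $\de\sim D$.

In both cases $\eta\simeq D/t$ is integrable. So the blowdown is unique, and we rotate it to $p$. The rest of (a) follows by integration.

(b) We have $|g_t|\le C\eta\le CD^2$. Within distance $D^{1/2}$ of any large time there is a time at which $\|f\|_{L^2}\le C\eta_1$, where $\eta_1=\eta D^{-1/4}$. Between the two times $g$ changes by $o(D^2)$. Apply Lemma~\ref{junction} with $\eta_1$ in place of $\eta$. Since $\eta_1^{2/3}=o(D)$, (II) holds at $\vp=0$ and (I) at $\vp=\pi$. So, at all large times and with $s=|\vp|+D$,
\begin{equation}\label{c0}
|g-D^2U_\theta(\vp/D)|\le(o(1)+C\vp^2)s^2\qquad\text{for }|\vp|\le1.
\end{equation}
Also, for each $\e>0$, we have $g\ne0$ if $(\frac12+\e)D\le|\vp-\pi|\le\pi$, and $g=o(D^2)$ if $|\vp-\pi|\le(\frac12-\e)D$. By \eqref{nondeg}, $g=0$ for $|\vp-\pi|\le(\frac12-2\e)D$.

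(c) For $|\vp|\le3$ we have $|g|\simeq s^2$. Let $\cA(t,\vp)\ge0$ be symmetric matrices such that $D^2\cA(t,Dy)\to(I-\hat U_\theta\otimes\hat U_\theta)/|U_\theta|$ uniformly for $|y|\le1$. No nonzero constant vector is in the kernel of this limit for all $y$. By Poincar\'e's inequality on $|\vp|\le D$ and Hardy's inequality outside,
$$\int|v|^2s^{-2}\,d\vp\le C\int\left(|v'|^2+\cA v\cdot v\right)d\vp .$$
Hence solutions of $v_{tt}+4v_t+4v+v''=\cA v+F$ satisfy
\begin{equation}\label{cacc}
\|\D v\|+\|v/s\|\le C(\|v\|+\|sF\|).
\end{equation}
Here the norms on the right are in $L^2$ of a rectangle of unit size centered on $\{\vp=0\}$, and those on the left are over a slightly smaller one.

Let $\cA$ be the differential of $a\mapsto\hat a$ at $g$. We show by induction that the left side of \eqref{cacc} is $O(\eta)$ for $v=\p_t^jg$. For $j=1$ we have $F=0$. The bounds of orders $i$ and $i+1$ imply $|\p_t^ig|\le C\eta\le Cs^2$, and for $i=1$ this is already known. For $j\ge2$, $F$ is a sum of terms of size $s^{-2l}|\p_t^{j_1}g|\cdots|\p_t^{j_l}g|$, with $l\ge2$ and $\sum j_i=j$. All factors but one have order at most $j/2$, so they are $O(s^2)$. Thus $\|sF\|\le C\sum_{1\le i<j}\|\p_t^ig/s\|$, which closes the induction.

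In particular $f=O(\eta)$ on $[\vp_-,\vp_+]$ at all times. So Lemma~\ref{junction} applies there, and (I) is excluded because $\de\gg\eta^{2/3}$.
\end{proof}

\section{Existence of wedges}

We obtain a wedge by making the two halves of $p$ overlap slightly and following the solution to smaller scales.

\begin{proposition}\label{exist}
For each $\theta\in(0,2\pi/3]$ there is a wedge with blowdown $p_\theta$.
\end{proposition}

\begin{proof}
Write $(x,y)$ for $(x_1,x_2)$, and $e_\pm=e^{\pm i\theta/2}$. Let $u=u_\e$ solve \eqref{sys} in $B_{10}$ with boundary values
$$\tfrac12((\e x+y)^+)^2e_++\tfrac12((\e x-y)^+)^2e_- .$$
By uniqueness, $u(x,-y)=\overline{u(x,y)}$. The functions $(\ell\cdot u)^-$ and $|u-p|^2$ are subharmonic. So $u$ takes values in $\Sigma_\theta$, and $|u-p|\le C\e$. By Lemma~\ref{lin} and boundary estimates off the axis,
$$(u-p)/\e\to v:=x(y^+e_++y^-e_-).$$
Since $v$ is $2$-homogeneous and linear in $x$, Caccioppoli's inequality gives $\eta(1)=o(\e)$ and $\|u_{xx}\|_{L^1(B_5)}=o(\e)$. Also $\de(0)\sim2\e$.

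\emph{Step 1.} Let $S$ be the closed set of those $x$ for which $u(x,\cdot)$ has a zero in $[-1,1]$. At a zero of $u$ we have $\D u=0$, since $\Sigma_\theta$ contains no line. So for a.e.\ $x\in S\cap[-1,1]$, integration from a zero with $y\ge0$ gives
$$1+\e x+o(\e)=u_y(x,1)\cdot e_+\le1+\int_0^1|u_{xx}|\,dy .$$
For $x\in[-1,1]\setminus S$ we have $|u|_y(x,0)=0$ and $|u|_{yy}\ge1-|u_{xx}|$, so
$$1+\e x+o(\e)=|u|_y(x,1)\ge1-\int_0^1|u_{xx}|\,dy .$$
Thus, for fixed $a\in(0,1)$ and small $\e$, the set $S$ meets $(-a,0)$ and does not contain $(0,a)$. After a translation by $o(1)$ in $x$, we have $0\in\p S$. This does not affect the limits above.

\emph{Step 2.} Fix a small $\e_0$ and a large $\Lambda$. Let $t_\e\in[-\infty,0)$ be minimal such that $u$ is $\e_0$-close to $p$ on $(t_\e,0]$. Then $t_\e\to-\infty$. The only cones near $p$ lie in families $\cC_{\theta'}$. So by compactness $\de$ is small wherever $\eta$ is small.

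Let $I$ be the interval spanned by the neutral range in $(t_\e,0]$, shortened by $\Lambda$ at its finite ends. We have $\vs\ge0$ and $\kappa(\vt)\le0$. So Proposition~\ref{ode} gives on $I$
\begin{equation}\label{lyap}
\frac d{dt}(|\de|+\vs)\le-c\eta<0,\qquad\qquad\frac d{dt}|\de|\le-c\eta\quad\text{where }\vs\ge|\de| .
\end{equation}
Suppose $t_\e=-\infty$. By \eqref{weiss}, $\eta$ and $\de$ tend to $0$ at $-\infty$, so the first range is empty. If the neutral range is empty too, then $|\de(0)|\le C\int_{-\infty}^1\eta=o(\e)$, which is false. So $I$ is unbounded below. By the first inequality in \eqref{lyap}, $\vs\ge|\de|$ near $-\infty$. The second then contradicts $\de\to0$. Hence $t_\e$ is finite.

\emph{Step 3.} Along a subsequence, $u_\e^{t_\e}$ converges to a global solution $W$ with $\sup_{B_1}|W-p|=\e_0$. By symmetry and Proposition~\ref{tri}, its blowdown is $p_{\theta'}$ for one $\theta'$ near $\theta$. We show that $\theta'=\theta$.

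For $T>0$ let $\mu=\sup(\eta+|\de|)$ over $[t_\e+T,1]$. Since $M(p_{\theta'})=M(p)$, \eqref{weiss} shows that $\mu\to0$ as $\e\to0$ and then $T\to\infty$. On this time interval, the integral of $\eta$ outside $I$ is at most $C\mu$, by summing geometric series. By \eqref{lyap}, the same bound holds on any subinterval of $I$ where $\vs\ge|\de|$. We integrate $\dot\vs$ from $t_\e+T$ to the first later time at which $\vs\le|\de|$, or to $0$ if there is none. This gives $\vs(t_\e+T)\le C\mu+\vs(0)$. So $\theta'=\theta$.

\emph{Step 4.} Suppose $W$ is one-dimensional. It is then a symmetric function of $y$, different from $p$. By Appendix~\ref{app}, it either vanishes near $y=0$ or has no zero. In the first case $u_\e$ vanishes near the origin, by \eqref{nondeg}, which contradicts $0\in\p S$. To exclude the second, note that $u_\e(0,y_\e)=0$ for some $|y_\e|\le1$. Closeness to $p$ forces $|y_\e|\le e^{t_\e}$, so $W$ has a zero. Hence $W$ is a wedge.
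\end{proof}

\section{Uniqueness of wedges}

In this last section we compare two wedges, first fixing the scale and then the center. This completes the proofs of the main results.

\begin{proposition}\label{unique}
Two wedges with the same angle $\theta$ are similar.
\end{proposition}

\begin{proof}
Let $u$ and $u_*$ be the wedges, normalized as in Lemma~\ref{asym}. For large $T$ there is a unique $\tau=\tau(T)=o(T)$ with $\de(T)=\de_*(T+\tau)$. Put $\tilde u=u_*^\tau$ and $N(t)=N(u-\tilde u,t)$. A tilde marks the quantities belonging to $\tilde u$. For $t\ge T/2$, Lemma~\ref{asym} holds for $\tilde u$ with the same $D(t)$, uniformly as $T\to\infty$. We claim that
\begin{equation}\label{claim}
N(T)\le e^{-T/10}\qquad\text{for large }T.
\end{equation}
Suppose this fails along a sequence $T\to\infty$.

\emph{Step 1.} By Lemma~\ref{limit}, $N(t+1)\le(1+o(1))N(t)$ for $t\ge T/2$. So $N(i+1)\ge e^{-1/2}N(i)$ for some integer $i\in[T/2,3T/4]$; otherwise $N(T)\le e^{-T/8+o(T)}$. By Lemma~\ref{three} the inequality holds for all later integers. Hence, along any times $t\ge7T/8$, the normalized difference subconverges to a Jacobi field of degree $2$. In particular $N(t+1)\sim N(t)$. All errors below are uniform for $t\ge7T/8$.

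Put $w=g-\tilde g$, $I_+=(0,\pi)$, $I_-=(-\pi,0)$, and
\begin{gather*}
\alpha_\pm=-\frac8\pi\int_{I_\pm}w\cdot g',\qquad\beta_\pm=\frac{32}{3\pi}\int_{I_\pm}g\wedge w,\\
X=(\alpha_--\alpha_+,\ \beta_+-\beta_-,\ \alpha_++\alpha_-,\ \beta_++\beta_-).
\end{gather*}
Then $w=-\alpha_\pm p'+i\beta_\pm p+o(N)$, smoothly on compact subsets of $I_\pm$. So $|X|\simeq N$, $X$ changes by $o(N)$ in bounded time, and $\de-\tilde\de=X_1+o(N)$. By the choice of $\tau$,
\begin{equation}\label{start}
X_1(T)=o(|X(T)|).
\end{equation}

\emph{Step 2.} Let $F=E-\frac12|g_t|^2$. We show that at $\vp=0$
\begin{equation}\label{flux}
\begin{aligned}
F-\tilde F&=2\kappa(\vt)DX_1+\kappa'(\theta)D^2X_2+o(N/t),\\
L-\tilde L&=3\lambda(\theta)D^2X_1+o(N/t).
\end{aligned}
\end{equation}
For $|\vp|\le2$ we have $\hat g-\hat{\tilde g}=\cA w$, where $\cA$ is the mean of the differential of $a\mapsto\hat a$ over the segment from $\tilde g$ to $g$. By \eqref{c0}, the estimate \eqref{cacc} holds for this $\cA$. By Lemma~\ref{asym}(c), $|\p_t^j\cA|\le Cs^{-2}$. We apply \eqref{cacc} successively to $\p_t^jw$, $0\le j\le3$. At each time we obtain, in $L^2(-1,1)$,
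\begin{equation}\label{slice}
\sum_{j\le2}\left(\|\p_t^jw'\|+\|\p_t^jw/s\|\right)\le CN,\qquad\text{hence}\quad|w|+|w_t|\le Cs^{1/2}N .
\end{equation}
Let $h=g''-\hat g=-g_{tt}-4g_t-4g=O(s^2)$. We evaluate the first integrals $a_+$ and $\Psi_+$ on the data $(g,g')$ at $\vp$. Their $\vp$-derivatives are $\p_2a_+\cdot h$ and $\p_2\Psi_+\cdot h$. By \eqref{profile} and homogeneity, for $0\le\vp\le s_0$ with $s_0$ small,
$$|(a_+-\tilde a_+)'|+|(\Psi_+-\tilde\Psi_+)'|\le\frac Cs|h-\tilde h|+C|\tilde h|\Big(\frac{|w|}{s^3}+\frac{|w'|}{s^2}\Big).$$
By \eqref{slice}, the integral of the right side over $[0,s_0]$ is at most $Cs_0^{1/2}N$. At $\vp=s_0$ we linearize \eqref{firstint} at $p$, and find
$$a_+-\tilde a_+=\alpha_+\cos2s_0+o(N),\qquad\Psi_+-\tilde\Psi_+=\beta_++o(N).$$
The same holds on the other side, and $s_0$ is arbitrary. So at $\vp=0$,
$$a_\pm-\tilde a_\pm=\alpha_\pm+o(N),\qquad\Psi_\pm-\tilde\Psi_\pm=\beta_\pm+o(N).$$
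We now apply the mean value theorem to \eqref{kl}. The base values are given by \eqref{angle} and Lemma~\ref{asym}(a), and we have $|\kappa(\vt)|D+D^2\le C/t$. The extra term $2|g|^2-\frac12|g_t|^2$ in $F$ contributes $O(D^{5/2}N)$, by \eqref{slice}. This proves \eqref{flux}.

\emph{Step 3.} Put $P_\pm=\int_{I_\pm}g_t\cdot g'$ and $Q_\pm=\int_{I_\pm}g\wedge g_t$. Since $g$ vanishes near $\vp=\pi$, \eqref{polar} gives the exact identities
$$\dot P_\pm+4P_\pm=\pm F(t,0),\qquad\dot Q_\pm+4Q_\pm=\pm L(t,0).$$
Subtract the identities for $\tilde g$ and integrate from $7T/8$. For $t\ge T$ the initial terms are $O(e^{-T/2}e^{-4(t-T)})$. This is $o(N(t)/t)$, because \eqref{claim} fails. As the right sides of \eqref{flux} vary slowly, we get
$$P_\pm-\tilde P_\pm=\pm\tfrac14(F-\tilde F)+o(N/t),\qquad Q_\pm-\tilde Q_\pm=\pm\tfrac14(L-\tilde L)+o(N/t).$$
Next,
\begin{align*}
-\tfrac\pi8\dot\alpha_\pm&=P_\pm-\tilde P_\pm+\int_{I_\pm}(w\cdot g_t'-\tilde g_t\cdot w'),\\
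\tfrac{3\pi}{32}\dot\beta_\pm&=Q_\pm-\tilde Q_\pm+\int_{I_\pm}(g_t+\tilde g_t)\wedge w .
\end{align*}
Over a unit time interval the integrals contribute $O(\eta N)=o(N/t)$, by Caccioppoli's inequality. With \eqref{flux} and Lemma~\ref{asym}(a) we obtain, for $t\ge T$,
$$X(t+1)-X(t)=t^{-1}\big(BX(t)+o(|X(t)|)\big).$$
The matrix $B$ is zero outside its upper left $2\times2$ block. That block is
$$\begin{pmatrix}-2&0\\0&0\end{pmatrix}\ \text{ if }\theta<\frac{2\pi}3,\qquad\begin{pmatrix}-1&\frac12\sqrt{k_1/k_2}\\[2pt]\frac32\sqrt{k_2/k_1}&0\end{pmatrix}\ \text{ if }\theta=\frac{2\pi}3 .$$
The second block has eigenvalues $-\frac32$ and $\frac12$. In both cases $B$ is diagonalizable, and it has exactly one negative eigenvalue, whose eigenvector has $X_1\ne0$.

In an eigenbasis write $X=(X^-,X^+)$, where $X^-$ is the coordinate along that eigenvector. By \eqref{start}, $|X^+|\ge c|X^-|$ at time $T$. The recursion preserves this inequality, and gives $|X^+(t+1)|\ge(1-\frac1{4t})|X^+(t)|$. For fixed large $T$, $|X|$ therefore decays no faster than $t^{-1/4}$. But $|X|\le CD\le Ct^{-1/2}$. This proves \eqref{claim}.

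\emph{Step 4.} By \eqref{claim} and $N(t+1)\le CN(t)$, we have $|\de(t)-\de_*(t+\tau(T))|\le Ce^{-T/10}$ for $t\in[T,T+1]$. Since $-\dot\de_*\ge ct^{-2}$, this gives $|\tau(t)-\tau(T)|\le CT^2e^{-T/10}$. So $\tau$ converges exponentially to a limit $\tau_\infty$. From now on let $\tilde u=u_*^{\tau_\infty}$. Then $u-\tilde u$ has growth $2-\frac1{20}$.

For large $t$ consider the map
$$\xi\mapsto\big(|u^t|((0,1)+\xi),\ |u^t|((0,-1)+\xi)\big)$$
near $\xi=0\in\R^2$. It is bounded in $C^2$. By Lemma~\ref{asym}(a), its differential at $0$ has rows $(D/2,1)$ and $(D/2,-1)$, each entry up to a factor $1+o(1)$. The inverse has norm $O(t)$, while $u^t-\tilde u^t$ is exponentially small. So there is $\xi_t\to0$ such that $|u^t(\cdot+\xi_t)|=|\tilde u^t|$ at both points $(0,\pm1)$.

The variation $u^t(\cdot+\xi_t)-\tilde u^t$ has growth less than $2$. Suppose it is nonzero along a sequence $t\to\infty$. By Lemma~\ref{limit}, its normalization subconverges to $c_+y^+e_++c_-y^-e_-\neq0$. The choice of $\xi_t$ gives $c_\pm=0$, a contradiction. So $\tilde u$ is a translate of $u$.
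\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{wedge}]
Theorem~\ref{wedge} follows from Proposition~\ref{tri}, Lemma~\ref{asym}, and Propositions~\ref{exist} and \ref{unique}. Let $u$ be a global solution which is not of type (i). By Proposition~\ref{tri}, its blowdowns lie in one $\cV_k$ or one $\cC_\theta$. In the first case, Proposition~\ref{decay} and Theorem~\ref{vortex} give (iv). In the second, Proposition~\ref{planar} and Theorem~\ref{wedge} give (ii) or (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{almost}]
By \cite[Corollary 1]{DJS}, the rescalings $r^{-2}u(x_0+rx)$ are bounded in $C^{1,\alpha/2}(B_1)$ for all small $r$, with constants depending only on $n,\alpha,A$. If the statement failed along $u_j,x_j$ and $r_j\to0$, the rescalings would subconverge in $C^1_{\rm loc}(\R^n)$ to a map of quadratic growth. Their gauge functions tend to zero, so the limit solves \eqref{sys}, as in the proof of \cite[Lemma 7]{DJS}. This contradicts Theorem~\ref{main}.
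\end{proof}

\appendix
\section{One-dimensional solutions}\label{app}

For a solution of $U''=\hat U$ on $\R$, the energy $H=\frac12|U'|^2-|U|$ and the angular momentum $L=U\wedge U'$ are constant. If $L=0$, then $\hat U$ is constant and $|U|''=1$ on each interval where $U\ne0$. Up to translation, with unit vectors $e,e_\pm$, the solutions are then
\begin{align*}
U&=(\tfrac12y^2-H)e&&(H<0),\\
U&=\tfrac12((y-a_+)^+)^2e_++\tfrac12((y-a_-)^-)^2e_-,\quad-\infty\le a_-\le a_+\le\infty&&(H=0),\\
U&=(\tfrac12y|y|+\sqrt{2H}\,y)e&&(H>0).
\end{align*}

If $L\ne0$, then $U$ has no zero and lies in a plane, which we identify with $\C$. With $\rho=|U|$,
$$\rho'^2=2\rho+2H-L^2/\rho^2,\qquad\rho''=1+L^2/\rho^3,\qquad(\arg U)'=L/\rho^2 .$$
Define $a_\pm=\lim_{y\to\pm\infty}(y-\rho')$ and $\Psi_\pm=\lim_{y\to\pm\infty}\arg U$. In terms of the data at a point $y$,
\begin{equation}\label{firstint}
a_+=y-\rho'-L^2\int_y^\infty\rho^{-3},\qquad\Psi_+=\arg U+LI,\qquad I=\int_y^\infty\rho^{-2}.
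\end{equation}
These formulas make sense on the set $\mathcal D_+$ of data $(U,U')$ whose forward orbit avoids $0$, including those with $L=0$. Such an orbit eventually has $\rho'>0$. Taking $\rho$ as the variable of integration then shows that $\mathcal D_+$ is open and that the formulas are smooth in the data. Under $(U,U')\to(r^2U,rU')$, the functions $a_+-y$, $\Psi_+$ and $I$ are homogeneous of degrees $1$, $0$ and $-3$. The same holds backward.

Let $L>0$, and scale so that $\min\rho=1$. Then $H=L^2/2-1$, $a_--a_+=\int L^2\rho^{-3}>0$, and
$$\theta:=\Psi_+-\Psi_-=2\int_1^\infty\frac{d\rho}{\rho^2\sqrt{2(\rho-1)L^{-2}+1-\rho^{-2}}} .$$
As $L$ runs over $(0,\infty)$, $\theta$ increases from $0$ to $\pi$ with positive derivative. For $H=0$ we get
$$\theta=2\int_1^\infty\frac{d\rho}{\rho\sqrt{\rho^3-1}}=\frac{2\pi}3 .$$
By scaling, every orbit with $L>0$ therefore satisfies
\begin{equation}\label{kl}
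H=\kappa(\Psi_+-\Psi_-)\,(a_--a_+)^2,\qquad L=\lambda(\Psi_+-\Psi_-)\,(a_--a_+)^3 .
\end{equation}
Here $\kappa$ and $\lambda$ are smooth on $(0,\pi)$, $\lambda>0$, $\kappa(\theta)$ has the sign of $\theta-2\pi/3$, and $\kappa'(2\pi/3)>0$.

For $\theta<\pi$ we let $U_\theta$ be the orbit with $\Psi_\pm=\pm\theta/2$ and $a_\pm=\mp\frac12$. We put $U_\pi=\frac i2(y|y|+y)$, $\kappa(\pi)=\frac18$ and $\lambda(\pi)=0$. By the list above, a solution with $\hat U(\pm\infty)=e^{\pm i\theta/2}$, $0<\theta\le\pi$, either has $H=L=0$ or is a rescaled translate of $U_\theta$.

\end{document}
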